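# Piecewise rigidity and quasistatic brittle fracture in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a cracked John domain in $\mathbb R^n$ can be cut, at the cost of an arbitrarily small fraction of the crack area, into pieces on which the Friesecke–James–Müller rigidity estimate holds with a uniform constant. There is no exceptional set and no loss of exponent. We deduce the piecewise Korn inequality in $GSBD^p$ and the existence of Francfort–Marigo crack evolutions in linearized elasticity, in every dimension. Both were previously known only in the plane.

## 1. Results

Let $n\ge2$, $\mathcal H=\mathcal H^{n-1}$ and $s=(n-1)/n$. A *crack* in $\Omega$ is a Borel, countably $\mathcal H$-rectifiable subset of finite $\mathcal H$-measure. Inclusions between cracks are understood up to $\mathcal H$-null sets. We write $\partial^*E$ for the essential boundary of $E$ inside the ambient domain and $E^1$ for its set of density points. A *Caccioppoli partition* $(P_j)$ is one with $\sum_j\mathcal H(\partial^*P_j)<\infty$; null pieces are ignored.

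The spaces $GSBV^p$ and $GSBD^p$ are the usual ones [AFP, DM]: the jump set $J_u$ is a crack, and $\nabla u$, respectively the symmetric gradient $e(u)$, lies in $L^p$.

A bounded domain $\Omega$ is *$\beta$-John* ($\beta\ge1$) if every $x\in\Omega$ can be joined to a fixed $x_0$ by an arclength-parametrized curve in $\Omega$ with $\gamma(0)=x$ and $\operatorname{dist}(\gamma(\rho),\partial\Omega)\ge\rho/\beta$. Bounded Lipschitz domains are John.

**Theorem 1 (piecewise geometric rigidity).** Let $\Omega$ be $\beta$-John, $K$ a crack and $\theta\in(0,1)$. There is a Caccioppoli partition $(P_j)$ of $\Omega$ with
$$\sum_j\mathcal H(\partial^*P_j\setminus K)\le\theta\,\mathcal H(K)\tag{1.1}$$
and the following property. For every $p\in(1,\infty)$, every $y\in GSBV^p(\Omega;\mathbb R^n)$ with $J_y\subset K$ and every $j$, there are $R_j\in SO(n)$ and $b_j\in\mathbb R^n$ such that
$$\|\nabla y-R_j\|_{L^p(P_j)}+|P_j|^{-1/n}\|y-R_jx-b_j\|_{L^p(P_j)}\le C\|\operatorname{dist}(\nabla y,SO(n))\|_{L^p(P_j)},$$
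where $C=C(n,p,\beta,\theta)$.

**Theorem 2 (piecewise Korn inequality).** Suppose in addition that $\Omega$ is Lipschitz, and fix $p\in(1,\infty)$. There is a Caccioppoli partition satisfying (1.1) with the following property. For every $u\in GSBD^p(\Omega)$ with $J_u\subset K$ and every $j$, there is an affine map $a_j$ with skew gradient such that $(u-a_j)\chi_{P_j}\in GSBV^p$ and
$$\|\nabla(u-a_j)\|_{L^p(P_j)}+|P_j|^{-1/n}\|u-a_j\|_{L^p(P_j)}\le C(n,p,\beta,\theta)\|e(u)\|_{L^p(P_j)}.\tag{1.2}$$

For the evolution problem of Francfort and Marigo [FM], let $U\subset\Omega$ be bounded Lipschitz domains. The body is $U$, and its Dirichlet boundary is $\Omega\cap\partial U$. Let $\mathbb C$ be a symmetric positive definite elasticity tensor and $\psi\in W^{1,1}(0,1;H^1(\Omega;\mathbb R^n))$ the boundary displacement. Put
$$\langle\xi,\eta\rangle=\int_U\mathbb C\xi:\eta,\qquad \|\xi\|_U^2=\langle\xi,\xi\rangle,\qquad \mathcal E(u,\Gamma)=\tfrac12\|e(u)\|_U^2+\mathcal H(\Gamma),$$
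and $V=\{v\in GSBD^2(\Omega):v=0\text{ a.e. in }\Omega\setminus U\}$. A pair $(u,\Gamma)$ is *stable at time $t$* if $\Gamma\subset\Omega\cap\overline U$ is a crack, $u\in\psi(t)+V$, $J_u\subset\Gamma$, and
$$\tfrac12\|e(u)\|_U^2\le\tfrac12\|e(v)\|_U^2+\mathcal H(J_v\setminus\Gamma)\quad\text{for all }v\in\psi(t)+V.$$

**Theorem 3 (quasistatic crack growth).** Pairs stable at time $0$ exist. Each such pair $(u_0,\Gamma_0)$ is the initial value of a family $(u(t),\Gamma(t))_{t\in[0,1]}$ such that $\Gamma(t)$ is nondecreasing, $(u(t),\Gamma(t))$ is stable at time $t$ for every $t$, and
$$\mathcal E(u(t),\Gamma(t))=\mathcal E(u_0,\Gamma_0)+\int_0^t\langle e(u(\tau)),e(\dot\psi(\tau))\rangle\,d\tau.\tag{1.3}$$

### Previous results and what is new

*Nonlinear rigidity.* The estimate without cracks is due to Friesecke, James and Müller [FJM]. Chambolle, Giacomini and Ponsiglione [CGP] treated cracked bodies with zero elastic energy. Friedrich and Schmidt [FSc] gave a quantitative version for $n=2$. It assumes bounded gradients, modifies the deformation, and loses a power in the estimate of the full gradient. Quantitative estimates in higher dimensions have required control of second gradients or of curvature; see [FKZ]. Theorem 1 removes all these restrictions.

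*Korn's inequality.* Cagnetti, Chambolle and Scardia [CCS] proved it in every dimension outside an exceptional set, which can be all of $\Omega$ unless the crack is small. Friedrich [F1] proved the piecewise inequality for $n=2$, bounding the gradient in $L^p$, $p<2$, by $\|e(u)\|_2$. He left the critical exponent open [F1, Remark 2.2(vi)] and described higher dimensions as "currently out of reach". Friedrich and Solombrino [FSo] made the added length arbitrarily small, for $n=2$ and with only an $L^1$ gradient bound. Theorem 2 settles both of Friedrich's questions, with small added area and a partition independent of $u$.

*Evolutions.* Existence was known for antiplane shear [FL], for energies controlling the full gradient [DFT], and for planar linearized elasticity ([Ch] with a topological restriction, [FSo] without). The extension to higher dimensions was conjectured in [FSo], and I know of no earlier proof for $n\ge3$. Theorem 3 provides one. As in [FL, DFT, FSo], the cracks are rectifiable and are not claimed to be closed.

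### Method

Our approach is in the spirit of the local-to-global principle of Hurri-Syrjänen, Marola and Vähäkangas [HMV]. They show that local oscillation bounds give a global distributional inequality on John domains, by following chains and summing over their shadows. They also show that such an inequality forces a Sobolev–Poincaré inequality, which under a separation property forces the John condition [BK].

The planar theory cuts the body into John domains [F2]. We instead cut it into pieces satisfying the Sobolev–Poincaré condition, in isoperimetric form (§3), and prove a local-to-global inequality on these pieces (§§4–5). A covering argument along John curves, reminiscent of chains and shadows, supplies the summability needed in Lemma 5. That lemma uses compactness, so our constants are not explicit.

## 2. Tools

A $\beta$-John domain has the following properties, with constants depending only on $n$ and $\beta$.

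- **(J1)** $|E|^s\le C_*\mathcal H(\partial^*E)$ whenever $E\subset\Omega$ and $|E|\le|\Omega|/2$. This is the Sobolev–Poincaré inequality [Bo], [HMV, §§4–5].
- **(J2)** For some $\alpha>0$, $\int_{B(z,r)}\operatorname{dist}(x,\partial\Omega)^{-\alpha}dx\le Cr^{n-\alpha}$ for all $z\in\partial\Omega$, $r>0$ [HMV, (2.4)].
- **(J3)** Each point of $\Omega$ starts a 1-Lipschitz curve $\gamma:[0,\frac12\operatorname{diam}\Omega]\to\Omega$ with $\operatorname{dist}(\gamma(\rho),\partial\Omega)\ge\rho/\beta$. To see this, let the John curve stay at $x_0$ once it arrives.

We use the following published results, with $1<q<\infty$.

- **(T1)** [AFP, Theorems 4.8, 4.36, 5.29] On a bounded open set, let $w_k\in GSBV^q$ with $\|w_k\|_q+\|\nabla w_k\|_q+\mathcal H(J_{w_k})$ bounded. A subsequence converges a.e. to some $w\in GSBV^q$, with $\nabla w_k\rightharpoonup\nabla w$ and $\mathcal H(J_w)\le\liminf\mathcal H(J_{w_k})$. If the $w_k$ are uniformly bounded, then $\int W(\nabla w)\le\liminf\int W(\nabla w_k)$ for every quasiconvex $W$ with $c|F|^q-C\le W(F)\le C(1+|F|^q)$.
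- **(T2)** [FJM], [CS] For Sobolev maps on a cube, $\min_{R\in SO(n)}\|\nabla y-R\|_q\le C\|\operatorname{dist}(\nabla y,SO(n))\|_q$. By Jensen's inequality, the quasiconvex envelope of $\operatorname{dist}^q(\cdot,SO(n))$ is therefore at least $c\operatorname{dist}^q(\cdot,SO(n))$.
- **(T3)** [CGP] Let $v\in SBV$ on a cube with $\mathcal H(J_v)<\infty$. If $\nabla v\in SO(n)$ a.e., or if $e(v)=0$ a.e., then $v$ is affine on each piece of a Caccioppoli partition.
- **(T4)** [CCS] For $v\in GSBD^q$ on a cube $Q$ of side $\ell$, there are a matrix $A$ and a set $\omega$ with $|\omega|\le C\ell\,\mathcal H(J_v)$ and $\|\nabla v-A\|_{L^q(Q\setminus\omega)}\le C\|e(v)\|_{L^q(Q)}$.
- **(T5)** [CC1] On a bounded Lipschitz domain, each $u\in GSBD^q$ is a limit in measure of maps $u_k\in SBV^q$ with $e(u_k)\to e(u)$ in $L^q$ and $\mathcal H(J_{u_k}\triangle J_u)\to0$.
- **(T6)** [CC2] Let $u_k\in GSBD^2(\Omega)$ with $\|e(u_k)\|_2+\mathcal H(J_{u_k})$ bounded. Along a subsequence there is $u\in GSBD^2(\Omega)$, vanishing on $A_\infty=\{|u_k|\to\infty\}$, such that $u_k\to u$ a.e. and $e(u_k)\rightharpoonup e(u)$ in $L^2$ on $\Omega\setminus A_\infty$.

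We also use slicing, the coarea formula $\int\mathcal H(\partial^*\{w>\lambda\}\setminus J_w)\,d\lambda=\int|\nabla w|$, and the structure and compactness theorems for Caccioppoli partitions [AFP, Theorems 4.17, 4.19]. In particular, $\mathcal H$-a.e. point lies in one $P_j^1$ or in exactly two $\partial^*P_j$. For a crack $K$, the functional $E\mapsto\mathcal H(\partial^*E\setminus K)$ is $L^1$-lower semicontinuous, as one sees by approximating $K$ from inside by compact sets.

## 3. Cutting the domain

Let $M\ge1$. A pair $(P,\Gamma)$ is *$M$-regular* if $P\subset\Omega$ has positive measure, $\Gamma\supset\partial^*P$ is a crack, and
$$\mathcal H(\Gamma\cap B(x,r))\le Mr^{n-1}\quad\text{for all balls},\tag{U}$$
$$\min(|E|,|P\setminus E|)^s\le M\,\mathcal H(\partial^*E\setminus\Gamma)\quad\text{for all }E\subset P\text{ of finite perimeter}.\tag{I}$$

**Proposition 4.** In the setting of Theorem 1, there are $M=M(n,\beta,\theta)$ and a Caccioppoli partition satisfying (1.1) such that each piece $P$ belongs to an $M$-regular pair $(P,\Gamma)$ with $K\cap P^1\subset\Gamma$.

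Step 1 of the proof is similar in spirit to a decomposition in [NY]. Producing good domains by minimizing a perimeter that is cheap along a given set is an idea of David and Semmes [DS].

*Proof.* **Step 1: removing concentrations.** Let $\mu=\mathcal H\llcorner K$, and let $\Lambda\ge4n$ be large. Consider the half-open dyadic subcubes of a cube $Q_0$ containing $\overline\Omega$ in its interior. For a family $\mathcal S$ of these, let $\mathcal S(Q)$ consist of the maximal cubes among the members strictly contained in $Q$, and put
$$w_{\mathcal S}(Q)=\mu\Big(Q\setminus\bigcup\mathcal S(Q)\Big)+\sum_{Q'\in\mathcal S(Q)}\mathcal H(\partial Q').$$

Build $\mathcal S_N$ by going through the generations $N,N-1,\dots,1$ and selecting $Q$ whenever $w_{\mathcal S_N}(Q)>\Lambda\ell(Q)^{n-1}$. A child $Q'$ contributes $w_{\mathcal S_N}(Q')$ to the weight of its parent if it is not selected, and $2n\ell(Q')^{n-1}$ if it is. Hence
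$$w_{\mathcal S_N}(Q)\le\mu(Q)-\frac\Lambda2\sum_{Q'\in\mathcal S_N,\ Q'\subsetneq Q}\ell(Q')^{n-1},$$
and $w_{\mathcal S_N}(Q)\le2\Lambda\ell(Q)^{n-1}$ in generations less than $N$. In particular, every selected cube is *heavy*, meaning $\mu(Q)>\Lambda\ell(Q)^{n-1}$.

Let $Z_i$ be the union of the heavy cubes of generation greater than $i$. The upper $(n-1)$-density of $\mu$ is at most 1 at $\mu$-a.e. point, so $\mu(Z_i)\to0$ if $\Lambda$ exceeds a dimensional constant.

Along a subsequence, $\mathcal S_N$ converges cube by cube to a family $\mathcal S$. For fixed $i$ and large $N$, the two families agree up to generation $i$, and the remaining members of $\mathcal S_N$ lie in $Z_i$. Letting $N\to\infty$ and then $i\to\infty$ gives
$$w_{\mathcal S}(Q)\le2\Lambda\ell(Q)^{n-1}\ \text{ for all }Q,\qquad\sum_{Q\in\mathcal S}\ell(Q)^{n-1}\le\frac2\Lambda\mathcal H(K).$$

Let $K_1=K\cup(\Omega\cap\bigcup_{Q\in\mathcal S}\partial Q)$, so that $\mathcal H(K_1\setminus K)\le4n\mathcal H(K)/\Lambda$. For $Q\in\mathcal S\cup\{Q_0\}$ put
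$$D_Q=(\Omega\cap Q)\setminus\bigcup\mathcal S(Q),\qquad\Sigma_Q=(K\cap D_Q)\cup\Big(\Omega\cap\bigcup_{Q'\in\mathcal S(Q)\cup\{Q\}}\partial Q'\Big).$$
By Borel–Cantelli, the sets $D_Q$ partition $\Omega$ up to a null set. Also $\partial^*D_Q\cup(K\cap D_Q^1)\subset\Sigma_Q\subset K_1$.

Let $Q''\subset Q$ be dyadic. Either $Q''$ lies in a member of $\mathcal S(Q)$, and $\Sigma_Q$ misses its interior, or $\mathcal H(\Sigma_Q\cap\operatorname{int}Q'')\le w_{\mathcal S}(Q'')$. Adding $\mathcal H(\partial Q'')$ and covering balls by cubes, we get
$$\mathcal H(\Sigma_Q\cap B(x,r))\le C\Lambda r^{n-1}.\tag{3.1}$$

**Step 2: a minimal partition.** Fix $D=D_Q$, $\Sigma=\Sigma_Q$ and $\varepsilon\in(0,1)$ with $(n+1)\varepsilon C_*\le1$. Among Caccioppoli partitions of $D$, ordered by decreasing volume, we minimize
$$\mathcal F=X-\varepsilon\sum_j|P_j|^s,\qquad X=\sum_j\mathcal H(\partial^*P_j\setminus\Sigma).$$

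By (J1), $\sum_{j\ge2}|P_j|^s\le C_*(X+2\mathcal H(\Sigma))$. So $X$ and $\sum_j|P_j|^s$ are bounded along a minimizing sequence. The tails $W_N=\bigcup_{j>N}P_j$ satisfy $|W_N|\le(|D|/N)^{1/n}\sum_j|P_j|^s$. Hence a subsequence converges, piece by piece, to a Caccioppoli partition of $D$. Each term of $\mathcal F$ is lower semicontinuous, so it remains to bound the tail of $\mathcal F$ from below.

Let $X_N$ and $Y_N$ be the sums over $j>N$ of $\mathcal H(\partial^*P_j\setminus\Sigma)$ and $\mathcal H(\partial^*P_j\cap\Sigma)$. For a.e. line $L$ parallel to a coordinate axis, $\Sigma\cap L$ is finite. Choose $\rho_L>0$ measurably so that the intervals of radius $\rho_L$ about its points are disjoint and lie in $\Omega$.

Suppose $\mathcal H^1(W_N\cap L)<\rho_L$ and $j>N$. Then every point of $\partial^*P_j\cap\Sigma\cap L$ has, in its interval, a second point of $\partial^*P_j\cap L$, which is not in $\Sigma$. On the other lines we use $\sum_j\#(\partial^*P_j\cap\Sigma\cap L)\le2\#(\Sigma\cap L)$. The integral of this bound over those lines tends to zero with $|W_N|$. Summing over the $n$ directions gives $Y_N\le nX_N+o(1)$ as $N\to\infty$, uniformly along the sequence.

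By (J1), the tail of $\mathcal F$ is at least $X_N-\varepsilon C_*(X_N+Y_N)\ge-o(1)$. So the limit partition is a minimizer.

**Step 3: properties of the minimizer.** For a piece $P$ set $\Gamma=\Sigma\cup\partial^*P$. Splitting $P$ into $E$ and $P\setminus E$ gives
$$2\mathcal H(\partial^*E\setminus\Gamma)\ge\varepsilon\big(|E|^s+|P\setminus E|^s-|P|^s\big)\ge\varepsilon(2-2^s)\min(|E|,|P\setminus E|)^s.$$
This is (I).

For a ball $B$, compare with the partition into $D\cap B$ and the sets $P_j\setminus B$. With $X_B=\sum_j\mathcal H(B\cap\partial^*P_j\setminus\Sigma)$, minimality and (J1) give
$$X_B\le2\mathcal H(\partial B)+\varepsilon\sum_j|P_j\cap B|^s\le2\mathcal H(\partial B)+|B|^s+\varepsilon C_*\big(X_B+2\mathcal H(\Sigma\cap B)+2\mathcal H(\partial B)\big).$$
Absorbing $X_B$ and using (3.1) proves (U).

Finally, comparison with the trivial partition gives $X\le\varepsilon\sum_{j\ge2}|P_j|^s$, and hence $X\le2\varepsilon C_*\sum_j\mathcal H(\partial^*P_j\cap K_1)$. Summing over all pieces of all the $D_Q$,
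$$\sum_P\mathcal H(\partial^*P\setminus K)\le4\varepsilon C_*\mathcal H(K_1)+2\mathcal H(K_1\setminus K).$$
This is at most $\theta\mathcal H(K)$ for $\Lambda$ large and $\varepsilon$ small. ∎

We record two consequences of (I). For $x\in P^1$, the function $m(r)=|P\cap B(x,r)|$ satisfies $m^s\le Mm'$ a.e. while $m\le|P|/2$. Thus $B(x,nM|P|^{1/n})$ contains more than half of $P$, and any two such balls meet. So, up to a null set, $P$ lies in a ball of radius
$$r_P:=2nM|P|^{1/n}.$$

Next, let $w\in GSBV^p$ be scalar with $J_w\cap P^1\subset\Gamma$, and let $b$ be a median of $w$ on $P$. Apply (I) and the coarea formula to $\min((w-b)_\pm,N)^p\chi_P$, use Hölder's inequality, and let $N\to\infty$. This gives
$$\|w-b\|_{L^p(P)}\le2pM|P|^{1/n}\|\nabla w\|_{L^p(P)}.\tag{3.2}$$

## 4. The local estimate

Let $(P,\Gamma)$ be $M$-regular in a $\beta$-John domain $\Omega$, and let $q>1$. Let $y\in GSBV^q(\Omega;\mathbb R^n)$ satisfy $J_y\subset\Gamma$ and $y=\mathrm{id}$ off $P$. Put
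$$g=|\nabla y-I|,\qquad f=\operatorname{dist}(\nabla y,SO(n)),\qquad[h]_B=\Big(\frac1{|3B|}\int_{3B}h^q\Big)^{1/q},$$
with $f$ and $g$ extended by zero to $\mathbb R^n$.

**Lemma 5.** There is $C_0=C_0(n,M)\ge1$ such that for each $\sigma>0$ there is $\kappa=\kappa(n,q,\beta,M,\sigma)>0$ with the following property. If $B$ is a ball of radius $r\le r_P$ and $[f]_B\le\kappa[g]_B$, then:

- (a) $|B\cap\{g>C_0[g]_B\}|\le\sigma|B|$;
- (b) if $P\subset B$, then $\int_P|\nabla y-A|\le\sigma r^n[g]_B$ for some matrix $A$.

It is essential that $C_0$ does not depend on $\sigma$.

*Proof.* We specify $C_0$ in Step 6. Suppose the lemma fails for some $\sigma$. After rescaling so that $B=B_1$, we obtain counterexamples $\Omega_k,P_k,\Gamma_k,y_k$ with
$$|P_k|\ge c_0:=(2nM)^{-n},\qquad t_k:=[g_k]_{B_1}>0,\qquad[f_k]_{B_1}/t_k\to0.$$
We pass to subsequences freely. Since $g_k\le f_k+2\sqrt n$, we may assume $t_k\to t\in[0,\infty)$. Put $O_k=\Omega_k\cap B_3$ and $u_k=(y_k-\mathrm{id})/t_k$. Extend $\nabla u_k$ by zero. Then $\nabla u_k\rightharpoonup A$ in $L^q(B_3)$ for some matrix field with $\int_{B_3}|A|^q\le|B_3|$.

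**Step 1: the limit domain.** The functions $\min(1,\operatorname{dist}(\cdot,\mathbb R^n\setminus\Omega_k))$ converge locally uniformly to some $d$. Let $G=B_3\cap\{d>0\}$. Each compact subset of $G$ eventually lies in $O_k$, and $|O_k\triangle G|\to0$ by (J2).

By (J3) and Arzelà–Ascoli, there is $\rho_0\in(0,\frac14]$ such that every $x\in G\cap B_2$ starts a 1-Lipschitz curve $\gamma$ with
$$B(\gamma(\rho),\rho/\beta)\subset G\cap B(x,2\rho)\quad\text{for }0<\rho\le\rho_0.\tag{4.1}$$

**Step 2: bounded modifications.** Fix $T\ge1$. For each component $w$ of $u_k$, the coarea formula gives $c\in(0,T)$ with
$$\sum_{m\in\mathbb Z}\mathcal H\big(O_k\cap\partial^*\{w>c+mT\}\setminus\Gamma_k\big)\le C/T.$$
Reduce $w-c$ modulo $T$, as in [F1, Theorem 2.3]. This produces $v_k\in SBV(O_k;\mathbb R^n)$ with
$$|v_k|\le nT,\qquad\nabla v_k=\nabla u_k,\qquad\mathcal H(J_{v_k}\setminus\Gamma_k)\le C/T.$$
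By (U), $\mathcal H(J_{v_k})$ is bounded. By (T1), $v_k\to v$ a.e. in $G$, where $v\in SBV(G;\mathbb R^n)$, $\mathcal H(J_v)<\infty$ and $\nabla v=A$. The map $v$ depends on $T$, but $A$ does not.

**Step 3: strong convergence.** Let $Q\Subset G$ be a cube.

Suppose $t>0$. Apply (T1) and (T2) to $\mathrm{id}+t_kv_k$ to get $I+tA\in SO(n)$ a.e. in $Q$. Choose rotation fields $R_k$ with $|\nabla y_k-R_k|=f_k$. They converge weakly to $I+tA$ and have the same pointwise norm as this limit, so they converge in $L^2(Q)$. Hence $\nabla u_k\to A$ in $L^1(Q)$.

Suppose $t=0$. Then $t_k^{-1}\operatorname{dist}(I+t_kF,SO(n))\to|\operatorname{sym}F|$ uniformly for bounded $F$. So $e(v_k)\to0$ in measure, and hence in $L^{q_1}(Q)$ for $1<q_1<q$. In particular $A$ is skew. Apply (T4) on each cube of a grid of mesh $\delta$ in $Q$. Outside a set of measure $C\delta$, the field $\nabla u_k$ is $o(1)$-close in $L^{q_1}$ to a field that is constant on the grid cubes. For fixed $\delta$, these constants are bounded in $k$ on the cubes that are at most half exceptional. The other cubes have total volume at most $C\delta$. Thus $(\nabla u_k)$ is precompact in measure, and again $\nabla u_k\to A$ in $L^1(Q)$.

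In both cases, equi-integrability and Step 1 give $\nabla u_k\to A$ in $L^1(B_3)$, with $A=0$ off $G$.

By (T3), applied on cubes to $\mathrm{id}+tv$ or to $v$, we can write $v=\sum_ja_j\chi_{E_j}$ in $G$. Here the $E_j$ form a locally Caccioppoli partition and the $a_j$ are distinct affine maps. Neither a difference of two rotations nor a skew matrix has rank one. So each $\nabla a_i-\nabla a_j$ is zero or has rank at least two. Distinct $a_i$ and $a_j$ therefore agree only on an $\mathcal H$-null set, and
$$\sum_j\mathcal H(G\cap\partial^*E_j)\le2\mathcal H(J_v)<\infty.\tag{4.2}$$

**Step 4: chains and shadows.** We claim that there are numbers $h_j$ with $\sum_jh_j<\infty$ and
$$|E_j\cap B_2\cap S|\le h_j\operatorname{width}(S)\quad\text{for every slab }S.\tag{4.3}$$

It suffices to treat those $j$ with $|E_j|<\frac12|B_{\rho_0/\beta}|$, since only finitely many others exist. Let $x\in G\cap B_2$ be a density point of $E_j$, and follow the chain of balls (4.1). The proportion of the ball occupied by $E_j$ is continuous in $\rho$, tends to 1 as $\rho\to0$, and is less than $\frac12$ at $\rho_0$. So it equals $\frac12$ at some $\rho_x$.

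The relative isoperimetric inequality in that ball gives
$$\rho_x^{n-1}\le C\,\mathcal H\big(G\cap\partial^*E_j\cap B(x,2\rho_x)\big).$$
Apply Vitali's lemma to the shadows $B(x,2\rho_x)$. It covers almost all of $E_j\cap B_2$ by balls whose radii satisfy $\sum r^{n-1}\le C\mathcal H(G\cap\partial^*E_j)$. Together with (4.2), this proves the claim.

**Step 5: level sets of $A$ can be cut out at vanishing cost.** Fix $i$ and put
$$\eta(\tau)=\frac1\tau\sum_{j\ne i}|\nabla a_j-\nabla a_i|\,\big|E_j\cap B_2\cap\{|a_j-a_i|\le\tau\}\big|.$$
By the rank condition, each term is $O(\tau)$. When $\nabla a_j\ne\nabla a_i$, the set $\{|a_j-a_i|\le\tau\}$ lies in a slab of width $C\tau/|\nabla a_j-\nabla a_i|$. So the $j$th term is at most $Ch_j$ by (4.3). By dominated convergence, $\eta(\tau)\to0$ as $\tau\to0$.

By Step 3,
$$\limsup_k\int_{\Omega_k\cap B_2\cap\{|v_k-a_i|<\tau\}}|\nabla v_k-\nabla a_i|\le\tau\eta(\tau).$$
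The coarea formula gives levels $\lambda_k\in(\tau/2,\tau)$ for which $F_k^i=\Omega_k\cap B_2\cap\{|v_k-a_i|<\lambda_k\}$ satisfies
$$\limsup_k\mathcal H(B_2\cap\partial^*F_k^i\setminus J_{v_k})\le2\eta(\tau),\qquad\limsup_k|F_k^i\triangle(E_i\cap B_2)|\le|\{0<|v-a_i|\le\tau\}|.$$
Both bounds tend to zero with $\tau$.

Now let $A_0\ne0$ be such that $E=B_2\cap\{A=A_0\}$ has positive measure. Choose $T$ large, then finitely many $E_i$ with $\nabla a_i=A_0$ that nearly exhaust $E$, then $\tau$ small. Take the union of the corresponding $F_k^i$. A diagonal argument gives sets $F_k$ with
$$|F_k\triangle E|\to0,\qquad\mathcal H(B_2\cap\partial^*F_k\setminus\Gamma_k)\to0.\tag{4.4}$$
Since $\nabla u_k=0$ off $P_k$ and $A_0\ne0$, we have $|E\setminus P_k|\to0$. Since $\partial^*P_k\subset\Gamma_k$, we may intersect with $P_k$ and assume $F_k\subset P_k$.

**Step 6: conclusion.** Suppose $E$ has a density point $x\in B_1$. Fix $\rho_1=\rho_1(n,M)\le1$ with $|B_{\rho_1}|\le c_0/2$. By (I) and (4.4), for a.e. $\rho<\rho_1$,
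$$|F_k\cap B(x,\rho)|^s\le M\,\mathcal H(F_k\cap\partial B(x,\rho))+o(1),$$
with an error independent of $\rho$. Integrate over intervals of radii and let $k\to\infty$. Then $m(\rho)=|E\cap B(x,\rho)|>0$ satisfies $m^s\le Mm'$ a.e. Hence $|E|\ge c_1:=(\rho_1/(nM))^n$, and so $|A_0|\le(|B_3|/c_1)^{1/q}\le|B_3|/c_1$.

As $A$ takes countably many values, $|A|\le|B_3|/c_1$ a.e. in $B_1$. By strong convergence, (a) holds for large $k$ with $C_0=2|B_3|/c_1$.

So (b) must fail for large $k$, and in particular $P_k\subset B_1$. If $A=0$, then $\int_{P_k}|\nabla u_k|\to0$. Otherwise choose $A_0$ and $F_k$ as in Step 5. Then (I) and (4.4) give $|P_k\setminus F_k|\to0$, so $\int_{P_k}|\nabla u_k-A_0|\to0$. In either case (b) holds for large $k$, a contradiction. ∎

## 5. From local to global

We globalize Lemma 5 by a John–Nirenberg type distributional inequality, in the form used by Caffarelli and Peral [CP].

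*Proof of Theorem 1.* Take the partition of Proposition 4 and one of its pairs $(P,\Gamma)$. Rescale so that $|P|=1$. Let $R\in SO(n)$ minimize $\int_P|\nabla y-R|$. Replace $y$ by $R^Ty$ on $P$ and by the identity elsewhere. We are then in the setting of §4, with $q=(1+p)/2$, and $g\in L^p$.

Write $\mathcal M_qh=(\mathcal M(h^q))^{1/q}$, where $\mathcal M$ is the uncentered maximal operator. The operator $\mathcal M_q$ is bounded on $L^p$. Let $\lambda_0\le C\|g\|_q$ be the supremum of $[g]_B$ over balls of radius at least $r_P/5$.

Fix $\lambda>\lambda_0$. Almost every $x$ with $g(x)>\lambda$ is the center of a largest ball with $[g]_B=\lambda$, and this ball has radius less than $r_P/5$. Choose disjoint balls $B^i$ of this kind such that the $5B^i$ cover almost all of $\{g>\lambda\}$. Then $5^{-n}\lambda\le[g]_{5B^i}\le\lambda$ and $B^i\subset\{\mathcal M_qg\ge\lambda\}$.

For each $i$, either Lemma 5(a) applies to $5B^i$, or $B^i\subset\{\mathcal M_qf\ge5^{-n}\kappa\lambda\}$. Summing over $i$,
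$$|\{g>C_0\lambda\}|\le5^n\sigma|\{\mathcal M_qg\ge\lambda\}|+5^n|\{\mathcal M_qf\ge5^{-n}\kappa\lambda\}|.$$
Multiply by $p\lambda^{p-1}$ and integrate, using $|P|=1$ for $\lambda\le\lambda_0$:
$$C_0^{-p}\|g\|_p^p\le\lambda_0^p+C\sigma\|g\|_p^p+C\kappa^{-p}\|f\|_p^p.$$
Since $C_0$ is independent of $\sigma$, we can choose $\sigma$ small and absorb the middle term. Interpolating $\|g\|_q$ between $\|g\|_1$ and $\|g\|_p$ then gives
$$\|g\|_p\le C_1(\|g\|_1+\|f\|_p).\tag{5.1}$$

Now use Lemma 5 with a new parameter $\sigma'$ and the corresponding $\kappa'$, on a ball $B\supset P$ of radius $r_P$. If $[f]_B>\kappa'[g]_B$, then $\|g\|_1\le\|f\|_p/\kappa'$. Otherwise, (b) gives a matrix $A$ with $\int_P|\nabla y-A|\le C\sigma'\|g\|_p$. Let $R'$ be a rotation nearest to $A$. By the choice of $R$,
$$\|g\|_1\le\int_P|\nabla y-R'|\le2\int_P|\nabla y-A|+\|f\|_1\le2C\sigma'\|g\|_p+\|f\|_p.$$
For small $\sigma'$, (5.1) gives $\|g\|_p\le C\|f\|_p$ in both cases. The zero-order estimate follows from (3.2). ∎

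*Proof of Theorem 2.* First let $u\in GSBV^p$, and apply Theorem 1 to $\mathrm{id}+\delta u$. The partition does not depend on $\delta$. By dominated convergence, $\delta^{-1}\operatorname{dist}(I+\delta\nabla u,SO(n))\to|e(u)|$ in $L^p$ as $\delta\to0$. The quantities $(R_j-I)/\delta$ and $b_j/\delta$ stay bounded, and limit points of the former are skew. This proves (1.2) for such $u$.

The class $\{u\in GSBD^p:J_u\subset K\}$ is separable for convergence in measure together with $L^p$ convergence of strains. Take a dense sequence and approximate its first $k$ members by (T5). Adding the jump sets of the approximants to $K$ gives cracks $K_k\supset K$ with $\mathcal H(K_k\setminus K)\to0$. Every $u$ in the class is then a limit, in this sense, of maps $u_k\in SBV^p$ with $J_{u_k}\subset K_k$.

Let $(P_j^k)_j$ be the partition for $K_k$, ordered by volume. Along a subsequence it converges to a Caccioppoli partition $(P_j)$. This limit is independent of $u$ and satisfies (1.1) by lower semicontinuity.

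Fix $u$ and $j$ with $|P_j|>0$, and let $a_j^k$ be given by (1.2) for $u_k$. An unbounded sequence of affine maps has a subsequence diverging a.e. So $(a_j^k)_k$ is bounded, and we may assume $a_j^k\to a_j$. Applying (T1) to $(u_k-a_j^k)\chi_{P_j^k}$ gives (1.2). ∎

## 6. Quasistatic crack growth

We follow the jump transfer strategy of Francfort and Larsen [FL], with Nitsche's reflection as in [FSo]. The notion of limit crack below is a local variant of the $\sigma$-convergences of [DFT, GP].

Let $(\Gamma_k)$ be cracks of bounded measure. For $B=B(x,r)\subset\Omega$ and a unit vector $\nu$, let $B^+=B\cap\{z:(z-x)\cdot\nu>0\}$ and
$$c_k(x,\nu,r)=\inf_{F\subset B}\Big\{r^{1-n}\mathcal H(B\cap\partial^*F\setminus\Gamma_k)+r^{-n}|F\triangle B^+|\Big\}.$$
This is even in $\nu$. We say that $(\Gamma_k)$ *captures* a crack $\Gamma$, with normal $\nu_\Gamma$, if
$$\lim_{r\to0}\limsup_kc_k(x,\nu_\Gamma(x),r)=0\quad\text{for }\mathcal H\text{-a.e. }x\in\Gamma.$$
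The property passes to subsequences and to countable unions of finite measure. A crack contained in every $\Gamma_k$ is captured: take for $F$ one side of a $C^1$ hypersurface in which the crack has density one at $x$.

**Lemma 6.** In (T6), suppose $J_{u_k}\subset\Gamma_k$. Then a further subsequence of $(\Gamma_k)$ captures $J_u$.

*Proof.* Fix $\theta$ and apply Theorem 2 to $\Gamma_k$ and $u_k$, ordering the pieces by volume. Put
$$w_j^k=(u_k-a_j^k)\chi_{P_j^k},\qquad S_k=\bigcup_j\partial^*P_j^k\setminus\Gamma_k.$$
Along a subsequence:

- the partitions converge to a Caccioppoli partition $(P_j)$;
- $w_j^k\to w_j\in GSBV^2$ a.e., by (T1);
- each $(a_j^k)_k$ either converges to some $a_j$ or diverges a.e.;
- $\mathcal H\llcorner S_k$ converges weakly* to a measure $\pi$ of mass at most $C\theta$.

On $P_j$ we have either $u=w_j+a_j$ or $u=0$. So $J_u\subset\bigcup_j(J_{w_j}\cup\partial^*P_j)$. Hence $J_u$ is covered by the jump sets of countably many bounded scalar functions $w$, namely the $\chi_{P_j}$ and the truncated components of the $w_j$. Each is an $L^1$ limit of functions $w^k\in SBV$ with $J_{w^k}\subset\Gamma_k\cup S_k$. We may assume $|\nabla w^k|\rightharpoonup h$ in $L^2$, for some $h$ depending on $w$.

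At $\mathcal H$-a.e. $x\in J_w\cap J_u$, the two normals agree up to sign and $\int_{B(x,r)}h=o(r^{n-1})$. Take $F=B\cap\{w^k>\lambda\}$, with $\lambda$ in the middle third of the interval between the traces of $w$ at $x$. Then $\limsup_k|F\triangle B^+|=o(r^n)$. By the coarea formula, $\lambda$ can be chosen so that $\mathcal H(B\cap\partial^*F\setminus J_{w^k})\le C_x\int_B|\nabla w^k|$. Therefore
$$\limsup_{r\to0}\limsup_kc_k(x,\nu,r)\le\limsup_{r\to0}r^{1-n}\pi(\overline B(x,r)).$$
The right side exceeds $\sqrt\theta$ only on a set of $\mathcal H$-measure at most $C\sqrt\theta$ [AFP, Theorem 2.56]. Take $\theta=4^{-m}$, pass to a diagonal subsequence, and apply Borel–Cantelli. ∎

**Lemma 7 (jump transfer).** Let $(\Gamma_k)$ capture $\Gamma$.

- (a) $\mathcal H(\Gamma)\le\liminf_k\mathcal H(\Gamma_k)$.
- (b) If all $\Gamma_k\subset\overline U$, then for each $\varphi\in V$ there are $\varphi_k\in V$ with $e(\varphi_k)\to e(\varphi)$ in $L^2$ and $\limsup_k\mathcal H(J_{\varphi_k}\setminus\Gamma_k)\le\mathcal H(J_\varphi\setminus\Gamma)$.

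*Proof.* Let $\Gamma'=\Gamma$ in (a) and $\Gamma'=\Gamma\cap J_\varphi$ in (b). Fix $\delta\in(0,\frac1{10})$. At $x\in\Gamma'$ use coordinates $z=(z',z_n)$ centered at $x$, with $z_n$ along the normal. For $B=B(x,r)$ let
$$S=\{|z'|<(1-5\delta)r,\ |z_n|<\delta r\},\qquad S'=\{|z'|<(1-5\delta)r,\ |z_n|<5\delta r\}\subset B.$$
For $\mathcal H$-a.e. $x\in\Gamma'$ and all small $r\le1$:

1. $\limsup_kc_k<\delta^2$, and $\mathcal H(\Gamma'\cap B)$ is within a factor $1\pm\delta$ of $\omega_{n-1}r^{n-1}$.
2. In case (b), $\mathcal H(J_\varphi\cap B\setminus S)\le C\delta r^{n-1}$.
3. In case (b), either $B\subset U$, or $x\in\partial U$ and, for a suitable orientation, $B\cap\{z_n<-\delta^2r\}\subset B\cap U\subset\{z_n<\delta^2r\}$.

By the Vitali–Besicovitch theorem, finitely many disjoint such balls cover $\Gamma'$ up to measure $\delta$. Their radii satisfy $\sum r^{n-1}\le C\mathcal H(\Gamma')$.

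For large $k$, each ball contains a set $F$ witnessing $c_k<\delta^2$. By Fubini's theorem, there is $h\in(\delta r/2,\delta r)$ such that the traces of $F$ and $B^+$ on $\{|z_n|=h\}$ differ on an area of at most $2\delta r^{n-1}$. Redefine $F$ to agree with $B^+$ on $\{|z_n|>h\}$. Then
$$\mathcal H(B\cap\partial^*F\setminus\Gamma_k)\le3\delta r^{n-1},\qquad|F\triangle B^+|\le\delta^2r^n.\tag{6.1}$$
Almost every vertical segment of $S$ meets $\partial^*F$. So $\mathcal H(\Gamma_k\cap B)\ge(1-C\delta)\omega_{n-1}r^{n-1}$. Summing over the balls and letting $\delta\to0$ proves (a).

For (b), first consider a ball centered on $\partial U$. Let $\zeta$ be a cutoff supported in $B$, equal to 1 on $(1-\delta)B\supset S$, with $|\nabla\zeta|\le2/(\delta r)$. Apply the $BV$ trace inequality in $\mathbb R^n\setminus\overline U$ to $\zeta\chi_{B\setminus F}$. By (6.1), property 3 and $\Gamma_k\subset\overline U$, the outer trace of $\chi_F$ vanishes on a part of $S\cap\partial U$ of area at most $C_U\delta r^{n-1}$. We may therefore replace $F$ by $F\cup(B\setminus U)$ and still have
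$$\mathcal H(S\cap\partial^*F\setminus\Gamma_k)\le C\delta r^{n-1}.$$

In every ball, extend $\varphi$ downward from $\{z_n>\delta r\}$ into $S$ by
$$\varphi^+(z)=3D_1\varphi(L_1z)-2D_2\varphi(L_2z),$$
where $D_m=\operatorname{diag}(1,\dots,1,-m)$ and $L_mz=(z',\delta r+m(\delta r-z_n))$. This is Nitsche's reflection; see [CC1, §2] for $GSBD$. The traces of $\varphi^+$ and $\varphi$ match across the top face of $S$. Moreover,
$$\|e(\varphi^+)\|_{L^2(S)}\le C\|e(\varphi)\|_{L^2(S')},\qquad\mathcal H(J_{\varphi^+}\cap S)\le C\mathcal H(J_\varphi\cap B\setminus S).$$
Define $\varphi^-$ symmetrically from below.

Set $\varphi_k=\varphi^+$ on $S\cap F$, $\varphi_k=\varphi^-$ on $S\setminus F$, and $\varphi_k=\varphi$ outside the sets $S$. In a boundary ball, $\varphi^+=0$ and $S\setminus U\subset F$, so $\varphi_k\in V$. No jump arises on the top or bottom of $S$, and its lateral area is at most $C\delta r^{n-1}$. Hence
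$$\mathcal H(J_{\varphi_k}\setminus\Gamma_k)\le\mathcal H(J_\varphi\setminus\Gamma)+\delta+C\delta\mathcal H(\Gamma'),\qquad\|e(\varphi_k)-e(\varphi)\|_2\le C\|e(\varphi)\|_{L^2(\bigcup S')}.$$
Since $|\bigcup S'|\le C\delta|\Omega|$, letting $\delta\to0$ slowly with $k$ proves (b). ∎

*Proof of Theorem 3.* We first note two facts about (T6). If $u_k\in\psi(t_k)+V$ and $t_k\to t$, then $A_\infty\subset U$ up to a null set, and $u\in\psi(t)+V$. Also $\langle e(u_k),e(u)\rangle\to\|e(u)\|_U^2$, because $e(u)=0$ on $A_\infty$. So the elastic energy is lower semicontinuous, and its convergence implies strong convergence of the strains on $U$.

**Step 1: discrete evolutions.** Given $t$ and a crack $\Gamma\subset\overline U$, the functional $v\mapsto\mathcal E(v,\Gamma\cup J_v)$ has a minimizer on $\psi(t)+V$. Indeed, let $(v_k)$ be a minimizing sequence with limit $v$ as in (T6). By Lemma 6, a subsequence of $(\Gamma\cup J_{v_k})$ captures $\Gamma\cup J_v$, and Lemma 7(a) applies. The resulting pair $(v,\Gamma\cup J_v)$ is stable. In particular, stable initial pairs exist.

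Start from $(u_0,\Gamma_0)$ and solve this problem successively at the times $i/k$. Let $(u_k(t),\Gamma_k(t))$ be the pair obtained at time $t_k=\lfloor kt\rfloor/k$. Testing stability with $\psi(t_k)$ bounds the strains uniformly. Testing each minimization with the previous displacement plus the increment of $\psi$ gives
$$\mathcal E(u_k(t),\Gamma_k(t))\le\mathcal E(u_0,\Gamma_0)+\int_0^{t_k}\langle e(u_k),e(\dot\psi)\rangle\,d\tau+o(1).\tag{6.2}$$
The error is at most the sum of the squared increments of $e(\psi)$, which tends to zero. So $\mathcal H(\Gamma_k(t))$ is uniformly bounded.

**Step 2: the limit crack.** For an infinite set $N\subset\mathbb N$, let $\Gamma^N(t)$ be the largest crack in $\overline U$ captured by $(\Gamma_k(t))_{k\in N}$. It exists by Lemma 7(a) and closure under countable unions, and it is nondecreasing in $t$. Put $m_N(t)=\mathcal H(\Gamma^N(t))$.

If $N'\setminus N$ is finite, then $\Gamma^N(t)\subset\Gamma^{N'}(t)$. Call $N$ *saturated at $t$* if equality holds for all such infinite $N'$. Every $N$ has a subset saturated at a given $t$. To find one, choose nested sets $N_l\subset N$ with
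$$m_{N_{l+1}}(t)\ge\sup_{N'\subset N_l}m_{N'}(t)-1/l$$
and take a diagonal subsequence. Saturation is inherited by subsequences.

By diagonalization, choose $N$ saturated at all rational $t\in[0,1]$. If $t<1$ is a continuity point of $m_N$ and $t'>t$ is rational, then $m_{N'}(t)\le m_{N'}(t')=m_N(t')$. Letting $t'\downarrow t$ shows that $N$ is saturated at $t$. A further diagonalization over the countably many remaining times gives an $N$ saturated at every $t$.

Restrict to $k\in N$ and put $\Gamma(t)=\Gamma^N(t)$. By Lemma 7(a), $\Gamma(0)=\Gamma_0$.

**Step 3: stability.** Fix $t$ and $v\in\psi(t)+V$. Apply Lemma 7(b) to $\varphi=v-\psi(t)$, and test discrete stability with $\psi(t_k)+\varphi_k$. This gives
$$\limsup_k\tfrac12\|e(u_k(t))\|_U^2\le\tfrac12\|e(v)\|_U^2+\mathcal H(J_v\setminus\Gamma(t)).\tag{6.3}$$
Let $u$ be any subsequential limit of $u_k(t)$ as in (T6). By Lemma 6 and saturation, $J_u\subset\Gamma(t)$. So $(u,\Gamma(t))$ is stable by (6.3). Taking $v=u$ in (6.3) shows that the strains converge strongly along this subsequence.

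Let $\Pi_t$ be the $\langle\cdot,\cdot\rangle$-orthogonal projection onto the closure of the linear space $\{e(\varphi)|_U:\varphi\in V,\ J_\varphi\subset\Gamma(t)\}$. Stability implies
$$e(u)=(I-\Pi_t)\,e(\psi(t))\quad\text{on }U.\tag{6.4}$$
So the limit strain does not depend on the subsequence. Choose one such limit as $u(t)$, with $u(0)=u_0$. Then $\|e(u_k(t))-e(u(t))\|_U\to0$ for every $t$.

**Step 4: energy balance.** Dominated convergence in (6.2), together with Lemma 7(a), gives "$\le$" in (1.3).

For the converse, let $t'<t''$ and $\Delta=e(\psi(t'')-\psi(t'))$. Test stability at $t'$ with $u(t'')-\psi(t'')+\psi(t')$:
$$\mathcal E(u(t''),\Gamma(t''))-\mathcal E(u(t'),\Gamma(t'))\ge\langle e(u(t'')),\Delta\rangle-\tfrac12\|\Delta\|_U^2.$$
The projections $\Pi_t$ are nondecreasing, so they have one-sided strong limits. By (6.4), $t\mapsto e(u(t))$ is bounded and continuous outside a countable set. Summing the last inequality over partitions of $[0,t]$ with mesh tending to zero gives "$\ge$" in (1.3). ∎
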